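\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Hy{\mathbb H}
\def\Om{\Omega}
\def\om{\omega}
\def\ga{\gamma}
\def\lam{\lambda}
\def\na{\nabla}
\def\pa{\partial}
\def\vp{\varphi}

\title{Rayleigh's conjecture for clamped plates\\ in the hyperbolic space $\mathbb H^n$, $n\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: 35P15, 35J40, 58J50, 26D10}
\footnotetext{\emph{Key words and phrases}: clamped plate, Rayleigh's conjecture, hyperbolic space, rearrangement, Hardy inequality}
\renewcommand{\thefootnote}{\arabic{footnote}}

\begin{abstract}
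We prove Rayleigh's conjecture for the clamped plate in the hyperbolic space $\Hy^n$ for every $n\geq4$ and every volume. That is, among the open sets $\Om\subset\Hy^n$ of prescribed volume, the fundamental tone
\[
\Gamma(\Om)=\inf_{u\in C_0^\infty(\Om)\setminus\{0\}}\frac{\int_\Om|\Delta u|^2dV}{\int_\Om u^2dV}
\]
is smallest for the geodesic ball. Up to null sets, there is no other bounded minimizer. In hyperbolic space the conjecture had been proved by Krist\'aly for small volumes in dimensions two and three, and our method does not cover these two dimensions. We rearrange both $|u|$ and an auxiliary function of $u$ and $|\na u|$, split the energy into a Euclidean part and an excess, and conclude with a one-dimensional Hardy inequality in the volume variable. The last two steps resemble a scheme that Nguyen used for Moser--Trudinger inequalities.
\end{abstract}

\section{Introduction}
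The fundamental tone of a clamped plate occupying an open set $\Om$ of a Riemannian manifold is
\begin{equation}\label{eq:tone}
\Gamma(\Om)=\inf_{u\in C_0^\infty(\Om)\setminus\{0\}}\frac{\int_\Om|\Delta u|^2dV}{\int_\Om u^2dV}.
\end{equation}
For a smooth bounded domain it is the first eigenvalue of $\Delta^2$ under the conditions $u=|\na u|=0$ on $\pa\Om$. Rayleigh \cite{Ray} conjectured in 1877 that the disc minimizes $\Gamma$ among plane domains of given area. Szeg\H{o} \cite{Sz} confirmed this when the first eigenfunction has one sign, but that hypothesis can fail. Talenti \cite{Ta} dealt with sign changes by symmetrizing the positive and negative parts on two different balls. Refinements of this two-ball method led to the proof of the conjecture in $\R^2$ by Nadirashvili \cite{Na}, and in $\R^2$ and $\R^3$ by Ashbaugh and Benguria \cite{AB}. For $n\geq4$ the method gives only a non-sharp bound \cite{AL}. Very recently, Suragan \cite{Su} and Dai, Sun and Zhang \cite{DSZ} settled the cases of $\R^4$ and $\R^5$. They use a nonlinear transformation of $u$ and $|\na u|$ to compare $\Gamma$ with the first Dirichlet eigenvalue, and an obstruction to this transformation in $\R^6$ is identified in \cite{DSZ}. See \cite{BL} for more on the history.

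The problem on curved spaces was studied by Krist\'aly \cite{K20,K22}. In the hyperbolic space $\Hy^n$ he proved that the geodesic ball is optimal when $n\in\{2,3\}$ and the volume is sufficiently small. As far as we know, for $n\geq4$ the optimality of the ball in $\Hy^n$ has not been established for any volume. Negative curvature causes a difficulty which is absent in $\R^n$. Bochner's formula on $\Hy^n$ reads
\begin{equation}\label{eq:Bochner}
\int_{\Hy^n}|\Delta u|^2dV=\int_{\Hy^n}\big(|\na^2u|^2-(n-1)|\na u|^2\big)dV,
\end{equation}
and on large domains the negative term has the same order as the left-hand side.

Our first result proves the conjecture in $\Hy^n$, $n\geq 4$, with no restriction on the volume. We write $|\Om|$ for the volume of $\Om$, and $\Om^\sharp$ for a geodesic ball of that volume.

\begin{theorem}\label{Main}
Let $n\geq4$. Every nonempty open set $\Om\subset\Hy^n$ of finite volume satisfies
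\begin{equation}\label{eq:main}
\Gamma(\Om)\geq\Gamma(\Om^\sharp).
\end{equation}
\end{theorem}

Nothing is assumed about the boundary of $\Om$, its topology, or the sign of an eigenfunction. The Euclidean inequality in the same dimensions is the small-volume limit of \eqref{eq:main}. We also determine the case of equality.

\begin{theorem}\label{Equality}
Let $n\geq4$. If $\Om$ is bounded and equality holds in \eqref{eq:main}, then $\Om$ coincides with a geodesic ball up to a set of measure zero.
\end{theorem}

We work in the volume variable and use a Hardy inequality, as in Nguyen's proof of improved Moser--Trudinger inequalities on $\Hy^n$ \cite{Ng} (see also \cite{Ng2}). He writes the energy of a symmetrized function as a weighted integral in the volume variable and splits the weight into the Euclidean one and an excess. The excess then pays for a term of lower order, by a one-dimensional Hardy inequality. An analogous excess appears twice in our proof.

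First, a geodesic sphere of radius $r$ has mean curvature $\coth r$, which is the Euclidean value $1/r$ plus an excess. We divide in the same proportion the part of \eqref{eq:Bochner} that contains the curvature of the level sets of $|u|$. The Euclidean share is integrated by parts. The other share is estimated by transferring each level set conformally to $\R^n$, and this absorbs the corresponding share of the negative term.

Second, the isoperimetric inequality is applied to the level sets of $|u|$ and also to those of $Q=|\na u|^2+2\Phi(|u|)$, where $\Phi$ is built from the rearrangement of $u$. The function $Q$ has the form of a classical $P$-function \cite{Sp}, and the idea of working with a function of both $u$ and $|\na u|$ in this problem is due to \cite{Su,DSZ}. The two families of level sets need not agree. Their disagreement disorders the weight in the resulting one-dimensional energy, but it also adds an excess to that weight. A Hardy inequality (Lemma \ref{Hardy}) shows that the excess pays for the disorder.

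The outcome is the following comparison between $u$ and its symmetric decreasing rearrangement $u^\sharp$.

\begin{theorem}\label{Key}
Let $n\geq4$ and let $\Om\subset\Hy^n$ be a nonempty open set of finite volume. For every $u\in W_0^{2,2}(\Om)$,
\begin{equation}\label{eq:key}
\int_\Om|\Delta u|^2dV-\Gamma(\Om^\sharp)\int_\Om u^2dV\geq\frac1{|\Om|}\Big(\int_\Om|\na u|\,dV-\int_{\Om^\sharp}|\na u^\sharp|\,dV\Big)^2.
\end{equation}
\end{theorem}

Theorems \ref{Main} and \ref{Equality} both follow from \eqref{eq:key}. The assumption $n\geq4$ is needed in \eqref{eq:level} and in Lemma \ref{Hardy}. We do not settle the remaining cases in $\Hy^2$ and $\Hy^3$.

Section 2 collects what we need about hyperbolic space, rearrangements, the clamped ball and Sobolev inequalities on hypersurfaces. The three theorems are proved in Section 3, beginning with Theorem \ref{Key}.

\section{Preliminaries}
\subsection{Background on hyperbolic spaces}
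Throughout, $n\geq4$, $m=n-1$, and $\om_m$ is the area of the unit sphere of $\R^n$. We realize $\Hy^n$ as the unit ball with the metric $4(1-|x|^2)^{-2}|dx|^2$. A geodesic ball $B_r$ has boundary area and volume
\[
I=\om_m\sinh^mr,\qquad s=\int_0^rI\,dr.
\]
A radial function $F$ may be regarded as a function of $r$ or of $s$. A prime always means $d/dr$, so that $\pa_sF=F'/I$. We write $F[s]$ for the value of $F$ at the radius corresponding to the volume $s$, and $\overline F$ for the mean value of $F$ over $B_r$. Put
\[
j=\frac sI,\qquad \ga=r\coth r,\qquad \eta=\frac{r^2}{\sinh^2r}.
\]
The Euclidean counterparts of these functions are $r/n$, $1$ and $1$. For smooth radial $F$ we have
\begin{equation}\label{eq:means}
F'=j\,\overline{\Delta F},\qquad j\,\overline F{}'=F-\overline F,\qquad j'=1-mj\coth r,\qquad \pa_s(rI)=1+m\ga.
\end{equation}

The following elementary fact will be used several times.

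\medskip
\noindent(P) \emph{Let $y,f,A$ be smooth on $[0,R)$, with $f(0)=0<f'(0)$ and $A(0)>0$. If $f>0$ and $fy'+Ay>0$ on $(0,R)$, then $y>0$ on $(0,R)$.}

\medskip
\noindent Indeed, $y\exp(\int A/f)$ is increasing and tends to $0$ as $r\to0$.

\begin{lemma}\label{elementary}
For $r>0$ the following hold.
\begin{itemize}
\item[(a)] $\ga>1$, $\ 0<\ga'<1$, $\ 0<\ga''<\frac23$, $\ \ga'''<0$ and $\ga\eta<1$.
\item[(b)] $j''<0$ and $0<j'\leq j/r\leq1/n$.
\end{itemize}
\end{lemma}
\begin{proof}
Direct computation gives $r\ga'=\ga-\eta$, $\eta'=-r\ga''$ and
\[
\ga''=\frac{2(\ga-1)}{\sinh^2r},\qquad \ga'''=\frac{3\sinh2r-2r(2+\cosh2r)}{\sinh^4r},\qquad(\ga\eta)'=\frac{r^2}2\ga'''.
\]
The numerator of $\ga'''$ is negative, as its Taylor series shows. Moreover $r>\tanh r$, $\ga'(0)=0$, $\ga'(\infty)=1$, $\ga''(0)=\frac23$ and $(\ga\eta)(0)=1$. This gives (a). From \eqref{eq:means} we obtain
\[
\sinh r\cosh r\,j''+(m\cosh^2r+1)j'=1,\qquad \sinh r\cosh r\,j'''+(m+2)\cosh^2r\,j''=-mj'\sinh2r.
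\]
By (P), $j'>0$ and then $j''<0$. Since $j(0)=0$ and $j'(0)=1/n$, (b) follows.
\end{proof}

\subsection{Symmetric decreasing rearrangements}
The isoperimetric inequality in $\Hy^n$ says that a set of finite volume $s>0$ has perimeter at least $I[s]$, with equality only for balls, up to null sets (see for instance \cite{BDS}). For a function $u$ vanishing outside a set of finite volume, let
\[
\mu_u(t)=|\{|u|>t\}|,\qquad u^*(s)=\inf\{t\geq0:\mu_u(t)\leq s\},
\]
and let $u^\sharp$ be the radial function with $u^\sharp[s]=u^*(s)$. For $u\in W_0^{1,2}(\Om)$ with $|\Om|<\infty$, the coarea formula gives
\begin{equation}\label{eq:deficit}
\mathcal D(u):=\int|\na u|\,dV-\int|\na u^\sharp|\,dV=\int_0^\infty\Big(\mathrm{Per}\{|u|>t\}-I[\mu_u(t)]\Big)dt\geq0.
\end{equation}
The functional $\mathcal D$ is continuous on $W_0^{1,2}(\Om)$. Indeed, along a convergent sequence the distribution functions converge almost everywhere, and $I[\mu_u(t)]\leq C\min\{1,t^{-2m/n}\}$ by Chebyshev's inequality.

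Let $G$ be an open set of finite volume and let $f\geq0$ be bounded and measurable on $G$. By Ryff's theorem \cite[Chapter 2]{BS} there is a measure preserving map $\sigma:G\to(0,|G|)$ with $f=f^*\circ\sigma$ almost everywhere. If $\tilde\sigma:G\to(0,|G|)$ is any measure preserving map and $F$ is bounded and non-decreasing, the Hardy--Littlewood inequality gives
\begin{equation}\label{eq:HL}
\int_GF[\sigma]\,f\,dV\leq\int_GF[\tilde\sigma]\,f\,dV.
\end{equation}

\subsection{The clamped ball}
Fix $R>0$. For $k>0$ let $X$ and $Z$ be the radial solutions of $\Delta X=-k^2X$ and $\Delta Z=k^2Z$ with $X(0)=Z(0)=1$. Then $Z$ and $Z'$ are positive for $r>0$. Let $k_0^2$ be the first Dirichlet eigenvalue of $B_R$, and let $k_1^2$ be its first positive radial Neumann eigenvalue. By McKean's bound \cite{McK} and Sturm's comparison theorem, $m/2<k_0<k_1$. Also $X'<0$ on $(0,R]$ if $k<k_1$, and $X'<0$ on $(0,R)$ if $k=k_1$. Hence $(XZ'-X'Z)(R)$ is positive for $k=k_0$ and negative for $k=k_1$. We fix $k\in(k_0,k_1)$ for which it vanishes, and set
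\[
U=X+cZ,\qquad c=-\frac{X'(R)}{Z'(R)}>0,\qquad P=-U'.
\]
Then $\Delta^2U=k^4U$ and $U(R)=U'(R)=0$. In particular,
\begin{equation}\label{eq:upper}
\Gamma(B_R)\leq k^4.
\end{equation}

By \eqref{eq:means}, the ratio $\epsilon=-cZ'/X'$ equals $c\overline Z/\overline X$. Here $\overline Z$ is increasing, while $\overline X$ is positive and decreasing. So $\epsilon$ increases strictly from $c$ to $\epsilon(R)=1$. Consequently $P=-X'(1-\epsilon)$ is positive on $(0,R)$, $P'(0)>0$, and $U>0$ on $[0,R)$. Define on $[0,R)$ the smooth functions
\begin{equation}\label{eq:defs}
\lam=\frac{(\Delta U)'}P=\frac{k^4j\overline U}P=k^2\,\frac{1+\epsilon}{1-\epsilon},\qquad \xi=\frac1r-\frac{P'}P,\qquad z=\frac\xi r-\frac{m\ga'}{2r}.
\end{equation}
The function $\lam$ is strictly increasing, and $\lam_0:=\lam(0)>m^2/4$. The equation $(P'+m\coth r\,P)'=-\lam P$ is equivalent to
\begin{equation}\label{eq:Riccati}
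r\xi'+(m\ga+2)\xi-r\xi^2=r\lam+m\ga',
\end{equation}
which may also be written as
\begin{equation}\label{eq:D}
D:=\pa_s(I\xi)=\xi^2+\lam-2z.
\end{equation}

\begin{lemma}\label{ball}
On $(0,R)$, the function $\xi$ is positive and increasing, the function $z$ is increasing, and $\lam U\leq\lam_0\overline U$.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:Riccati} and using Lemma \ref{elementary}, we find
\[
r\xi''+(m\ga+3-2r\xi)\xi'=r\lam'+m\ga''+\Big(\xi-\frac m2\ga'\Big)^2+\lam-\frac{m^2}4\ga'^2>0.
\]
Thus $\xi'>0$ by (P), and $\xi(0)=0$.

Substituting $\xi=rz+\frac m2\ga'$ in \eqref{eq:Riccati} gives
\[
rz'+(3+m\eta)z-r^2z^2=\lam-\frac m2\ga''-\frac{m^2}4\Big(1+\frac{1-\eta}{\sinh^2r}\Big).
\]
We differentiate this equation, using $\eta'=-r\ga''$ and
\[
-\Big(\frac{1-\eta}{\sinh^2r}\Big)'=\frac r2\ga''^2+\frac{2\ga(1-\ga\eta)}{r\sinh^2r}.
\]
The result is
\[
rz''+(4+m\eta-2r^2z)z'=\lam'+2r\Big(z+\frac m4\ga''\Big)^2-\frac m2\ga'''+\frac{m^2\ga(1-\ga\eta)}{2r\sinh^2r}>0,
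\]
so $z'>0$ by (P).

For the last claim, define the smooth function $\Xi$ by $(P/j)'=-\Xi P$. Then $P'=(j'/j-j\Xi)P$. By \eqref{eq:means}, $P/j=-\overline{\Delta U}$ and $j\Xi P=\Delta U-\overline{\Delta U}$, whence $(j\Xi P)'=(\lam-\Xi)P$. It follows that
\[
j\Xi'+(1+2j'-j^2\Xi)\Xi=\lam,\qquad j\Xi''+(1+3j'-2j^2\Xi)\Xi'=\lam'-2j''\Xi+2jj'\Xi^2.
\]
By (P) and Lemma \ref{elementary}, $\Xi>0$ and then $\Xi'>0$. Now consider
\[
F=\frac{\overline U}\lam-\frac U{\lam_0}=\frac P{k^4j}-\frac U{\lam_0}.
\]
It vanishes at $0$ and at $R$. Its derivative $F'=(\lam_0^{-1}-k^{-4}\Xi)P$ can change sign only from positive to negative. Hence $F\geq0$.
\end{proof}

\subsection{A Sobolev inequality on hypersurfaces}
We need a sharp quadratic form of the Michael--Simon inequality \cite{MS}. An inequality of this kind was obtained by OpenAI in work on the Cartan--Hadamard conjecture; see \cite{OA} and the discussion in \cite{ADNR}. We claim no novelty for the next lemma, and we prove the version we use for completeness. The differential inequality in the proof is modelled on an argument of Bakry and Ledoux \cite{BaLe}.

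\begin{lemma}\label{Sobolev}
Let $M\subset\Hy^{m+1}$, $m\geq3$, be a closed embedded hypersurface of area $|M|$, and let $h$ be the average of its principal curvatures. For every $f\in C^\infty(M)$,
\begin{equation}\label{eq:Sobolev}
\int_M\Big(\frac4{m(m-2)}|\na f|^2+(h^2-1)f^2\Big)dA\geq\Big(\frac{\om_m}{|M|}\Big)^{2/m}\int_Mf^2dA.
\end{equation}
\end{lemma}
\begin{proof}
The notation introduced in this proof is local to it. Put $c_m=\frac4{m(m-2)}$, $\alpha=\frac{m-2}2$ and $2^*=\frac{2m}{m-2}$. By H\"older's inequality, it suffices to bound the left-hand side from below by $\om_m^{2/m}\|f\|_{2^*}^2$. For this we may assume that $M$ is connected.

In a space of constant curvature $\kappa$, the Gauss equation reads $m(m-1)(h^2+\kappa)=\mathrm{Scal}_M+|A^\circ|^2$, where $A^\circ$ is the traceless second fundamental form. The Yamabe operator and $|A^\circ|^2$ are conformally covariant. Using the ball model, we may therefore suppose that $M\subset\R^{m+1}$. We have to show that
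\[
Y:=\inf_{\|f\|_{2^*}=1}\int_Mf\mathcal Lf\,dA\geq\om_m^{2/m},\qquad\mathcal L=-c_m\Delta_M+h^2.
\]
For $y\in\R^{m+1}$ and $\varepsilon\geq0$ let $\rho=\varepsilon^2+|x-y|^2$, and let $\zeta$ be the normal component of $x-y$. With a suitable orientation, $\Delta_M\rho=2m(1-h\zeta)$ and $|\na\rho|^2=4(\rho-\varepsilon^2-\zeta^2)$. Hence, where $\rho>0$,
\begin{equation}\label{eq:super}
\mathcal L\rho^{-\alpha}=\rho^{-\alpha-2}\big(4\varepsilon^2+(2\zeta-h\rho)^2\big)\geq4\varepsilon^2\rho^{-\alpha-2}.
\end{equation}

Suppose that $Y<\om_m^{2/m}$. The operator $\mathcal L$ is coercive, and below this threshold the infimum is attained by a smooth $f>0$, by Aubin's theorem \cite{Au}. Normalize $f$ so that $\mathcal Lf=f^{2^*-1}$. Then $\mathcal V:=\int f^{2^*}dA=Y^{m/2}<\om_m$. Let $d\nu=\mathcal V^{-1}f^{2^*}dA$, a probability measure. Testing the definition of $Y$ with $f\psi$ gives
\begin{equation}\label{eq:tight}
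\Big(\int|\psi|^{2^*}d\nu\Big)^{\frac\alpha{\alpha+1}}\leq\frac{c_m}{\mathcal V}\int f^2|\na\psi|^2dA+\int\psi^2d\nu.
\end{equation}

Put $g=f^{1/\alpha}$ and $d(x,y)=g(x)g(y)|x-y|^2$, and choose the origin so that $\int g\,x\,d\nu=0$. Take $y=0$ and $\varepsilon>0$ in \eqref{eq:super}. Picone's inequality gives $\mathcal V=\int f\mathcal Lf\,dA\geq4\varepsilon^2\int f^2\rho^{-2}dA$, that is, $4\varepsilon^2\int(g\rho)^{-2}d\nu\leq1$. By Jensen's inequality, $\int g(\varepsilon^2+|x|^2)d\nu\geq2\varepsilon$ for all $\varepsilon>0$. Therefore
\[
\iint d(x,y)\,d\nu(x)\,d\nu(y)=2\int g\,d\nu\int g|x|^2d\nu\geq2,
\]
and we can fix $y\in M$ with $\bar d:=\int d(\cdot,y)\,d\nu\geq2$.

For $t>0$ let $\tau=t\,d(\cdot,y)$ and $\psi=(1+\tau)^{-\alpha}$. By \eqref{eq:super} with $\varepsilon=0$, on $M\setminus\{y\}$ we have
\[
-c_m\,\mathrm{div}(f^2\na\tau^{-\alpha})+f^{2^*}\tau^{-\alpha}=f\mathcal L(f\tau^{-\alpha})\geq0.
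\]
Multiply by $\Theta=\alpha\int_0^\tau b^{\alpha+1}(1+b)^{-m}db$ and integrate by parts. There is no contribution from $y$, because $\Theta$ vanishes there and the flux is bounded. Since $\langle\na\tau^{-\alpha},\na\Theta\rangle=-|\na\psi|^2$, the right-hand side of \eqref{eq:tight} is at most $\int(\tau^{-\alpha}\Theta+\psi^2)d\nu$. Differentiation in $\tau$ shows that
\[
\Theta+\tau^\alpha\psi^2=\alpha\int_0^\tau b^{\alpha-1}(1+b)^{-m}db.
\]
Set $J(t)=\int(1+t\,d(\cdot,y))^{-m}d\nu$ and $H(t)=\alpha\int_0^tb^{\alpha-1}J(b)\,db$. We have proved that $J^{\alpha/(\alpha+1)}\leq t^{-\alpha}H$, or
\begin{equation}\label{eq:JH}
t^{\alpha+1}J\leq H^{1+1/\alpha}.
\end{equation}
This says that $H^{-1/\alpha}-1/t$ is non-decreasing. Its limit at $t=0$ is $2\bar d\geq4$, because $J=1-m\bar dt+O(t^2)$. Hence $H^{-1/\alpha}\geq4$, and \eqref{eq:JH} gives $t^{m/2}J\leq2^{-m}$. On the other hand, rescaling at $y$ and using Fatou's lemma,
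\[
\liminf_{t\to\infty}t^{m/2}J(t)\geq\frac1{\mathcal V}\int_{\R^m}\frac{dx}{(1+|x|^2)^m}=\frac{2^{-m}\om_m}{\mathcal V}.
\]
So $\mathcal V\geq\om_m$, a contradiction.
\end{proof}

\section{Proof of the main results}
\subsection{Proof of Theorem \ref{Key}}
Let $R$ be the radius of $\Om^\sharp$, and let $k,U,\lam,\xi,z,D$ be as in Section 2.3. In view of \eqref{eq:upper}, it suffices to prove
\begin{equation}\label{eq:goal}
\int|\Delta u|^2dV\geq k^4\int u^2dV+\frac{\mathcal D(u)^2}{|\Om|}.
\end{equation}
By density we may take $u\in C_0^\infty(\Om)$, $u\not\equiv0$. Put $G=\{u\neq0\}$, $w=|u|$ and $p=|\na u|$. We may also assume that $p>0$ almost everywhere in $G$. Indeed, the critical sets in $G$ of the functions $ue^{\varepsilon x_1}$, $\varepsilon\in\R$, are pairwise disjoint, so all but countably many of them are null. Since $s_0:=|G|<|\Om|$, the functions $\lam,\xi/r,z,D$ are bounded for $s\in[0,s_0]$.

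Write $\mu=\mu_u$, $v=u^*$ and $t_0=\max w$. For almost every $t\in(0,t_0)$, the level set $M_t=\{w=t\}$ is a closed hypersurface on which $p>0$. By the coarea formula, $\mu$ is absolutely continuous and strictly decreasing, with $-\dot\mu=\int_{M_t}p^{-1}dA$. Here and below a dot means $d/dt$. The inverse of $\mu$ is $v$, and $\sigma_1=\mu(w)$ is a measure preserving map from $G$ to $(0,s_0)$ with $w=v\circ\sigma_1$. For a radial function $F$ we write $F_1=F[\sigma_1]$. In formulas involving the level $t$, radial functions are evaluated at the volume $\mu(t)$. Set
\[
\delta(t)=\frac{|M_t|}I,\qquad q(t)=\frac I{|\dot\mu|}=I\,|\pa_sv|.
\]
The isoperimetric and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:q}
\delta\geq1,\qquad q\leq\max p,\qquad\int_{M_t}p\,dA\geq Iq.
\end{equation}
In particular $v$ is locally Lipschitz on $(0,s_0]$. In integrals over $G$, functions of $t$ are evaluated at $t=w$.

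We start by splitting the energy. Where $p>0$ in $G$, let $\nu=\na w/p$. Let $\na^\top$ be the gradient along the level sets, and let $T=\Delta w-\langle\na p,\nu\rangle$ be the trace of $\na^2w$ on their tangent spaces. Then $T^2=m^2h^2p^2$, with $h$ as in Lemma \ref{Sobolev}. Decomposing the Hessian in an adapted frame, as in \cite{SZ}, gives $|\na^2w|^2\geq|\na p|^2+|\na^\top p|^2+T^2/m$. Thus \eqref{eq:Bochner} implies
\begin{equation}\label{eq:split}
\int|\Delta u|^2dV\geq E_{\rm euc}+E_{\rm exc},
\end{equation}
where
\[
E_{\rm euc}=\int_G\Big(|\na p|^2+\frac{T^2}{m\ga_1}-\frac m{\ga_1}p^2\Big)dV,\qquad
E_{\rm exc}=\int_G\Big(1-\frac1{\ga_1}\Big)\big(|\na^\top p|^2+m(h^2-1)p^2\big)dV.
\]
Apply Lemma \ref{Sobolev} to $f=\sqrt p$ on $M_t$. Since $4/(m-2)\leq4$ and $\delta^{-2/m}\geq\delta^{-2}$, we get
\begin{equation}\label{eq:level}
\int_{M_t}\Big(\frac{|\na^\top p|^2}p+m(h^2-1)p\Big)dA\geq\frac m{\delta^2\sinh^2r}\int_{M_t}p\,dA.
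\end{equation}
By the coarea formula,
\begin{equation}\label{eq:exc}
E_{\rm exc}\geq\int_G\theta_1\delta^{-2}p^2dV,\qquad\theta:=\frac{m(\ga-1)}{\ga\sinh^2r}=\frac m\ga-\frac{m\ga'}r.
\end{equation}
Lemma \ref{elementary} shows that $\theta=m\ga''/(2\ga)\leq m/3$. Hence $\lam_0-\theta\geq m^2/4-m/3\geq1$.

We next estimate $E_{\rm euc}$. Given $N>0$, let $\vp$ be the solution on $[0,t_0]$ of
\begin{equation}\label{eq:phi}
\dot\vp=\frac\xi r+N(q-r\vp)_+,\qquad\vp(0)=0.
\end{equation}
The coefficients are bounded and measurable, so $\vp$ exists and is Lipschitz. It is increasing because $\xi>0$. Put
\[
\Phi(t)=\int_0^t\vp,\qquad Q=p^2+2\Phi(w).
\]
The function $Q$ is Lipschitz and compactly supported, and it vanishes almost everywhere outside $G$. In $G$ we have $\na Q=2p(\na p+\vp\nu)$. Extending $\vp$ as an odd function, we see that
\[
\int_G\vp(w)\Delta w\,dV=\int\vp(u)\Delta u\,dV=-\int_G\dot\vp\,p^2dV.
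\]
Together with $T^2/(m\ga_1)\geq-2\vp T-m\ga_1\vp^2$, this yields
\begin{equation}\label{eq:euc}
E_{\rm euc}\geq\int_G\Big(\frac{|\na Q|^2}{4p^2}+\Big(2\dot\vp-\frac m{\ga_1}\Big)p^2-(1+m\ga_1)\vp^2\Big)dV.
\end{equation}

Choose a measure preserving map $\sigma_2:G\to(0,s_0)$ with $Q=Q^*\circ\sigma_2$, and write $F_2=F[\sigma_2]$. We have $\sigma_2\geq\mu_Q(Q)$, and $\xi$ is positive and increasing. The coarea formula, the isoperimetric inequality and \eqref{eq:D} therefore give
\[
\int_G\xi_2|\na Q|\,dV\geq\int_0^\infty(I\xi)[\mu_Q(\tau)]\,d\tau=\int_0^{s_0}D\,Q^*ds=\int_GD_2\,Q\,dV.
\]
Since $|\na Q|^2/(4p^2)\geq\xi_2|\na Q|-\xi_2^2p^2$, we obtain
\[
\int_G\frac{|\na Q|^2}{4p^2}dV\geq\int_G\big((\lam_2-2z_2)Q+2\xi_2^2\Phi\big)dV.
\]
Both $z$ and $\xi^2$ are increasing by Lemma \ref{ball}. So \eqref{eq:HL} gives $\int z_2Q\leq\int z_1Q$ and $\int\xi_2^2\Phi\geq\int\xi_1^2\Phi$. Using \eqref{eq:D} once more, we arrive at
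\begin{equation}\label{eq:Q}
\int_G\frac{|\na Q|^2}{4p^2}dV\geq\int_G\big((\lam_2-2z_1)p^2+2(\lam_2-\lam_1)\Phi+2D_1\Phi\big)dV.
\end{equation}

Now combine \eqref{eq:split}, \eqref{eq:exc}, \eqref{eq:euc} and \eqref{eq:Q}. Since $2z=2\xi/r-m/\ga+\theta$, the total coefficient of $p^2$ is
\[
\lam_2\delta^{-2}+(\lam_2-\theta_1)(1-\delta^{-2})+2(\dot\vp-\xi/r).
\]
The middle term is at least $(1-\delta^{-1})^2$. By \eqref{eq:deficit}, $\int_G(1-\delta^{-1})p\,dV=\mathcal D(u)$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:sum}
\int|\Delta u|^2dV\geq\frac{\mathcal D(u)^2}{|\Om|}+\int_G\lam_2\delta^{-2}p^2dV+\mathcal R,
\end{equation}
where
\[
\mathcal R=\int_G\Big(2(\dot\vp-\xi/r)p^2+2D_1\Phi-(1+m\ga_1)\vp^2+2(\lam_2-\lam_1)\Phi\Big)dV.
\]

We pass to the volume variable. Define $a$ and $S$ on $(0,s_0)$ by
\[
\int_0^sa=\int_{\{\sigma_1<s\}}\frac{dV}{\lam_2},\qquad S(s)=\int_{\{\sigma_1<s\}}(\lam_2-\lam_1)\,dV.
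\]
Thus $a$ is the pseudo-rearrangement of $1/\lam_2$ in the sense of Alvino and Trombetti \cite{AT}. It satisfies $a(\mu(t))|\dot\mu|=\int_{M_t}(\lam_2p)^{-1}dA$. Applying the Cauchy--Schwarz inequality on each $M_t$, we find
\begin{equation}\label{eq:a}
\int_G\lam_2\delta^{-2}p^2dV\geq\int_0^{t_0}\frac{I^2}{a|\dot\mu|}\,dt=\int_0^{s_0}\frac{I^2(\pa_sv)^2}a\,ds.
\end{equation}
The functions $a$ and $S$ are related by
\begin{equation}\label{eq:Jensen}
S\geq0,\qquad0\leq\Sigma(s):=\int_0^s\Big(\frac1\lam-a\Big)\leq\frac{sS}{\lam_0(\lam_0s+S)}.
\end{equation}
To see this, restrict $\lam_2$ to the set $\{\sigma_1<s\}$, which has measure $s$, and rearrange it increasingly on $(0,s)$. Since $\sigma_2$ preserves measure and $\lam$ is increasing, the result has the form $\lam+d$ with $d\geq0$. Then
\[
S=\int_0^sd,\qquad\Sigma=\int_0^s\frac d{\lam(\lam+d)}\leq\int_0^s\frac d{\lam_0(\lam_0+d)},
\]
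and Jensen's inequality gives \eqref{eq:Jensen}.

Recall that $D=\pa_s(I\xi)$ and $1+m\ga=\pa_s(rI)$. The layer cake formula, \eqref{eq:q} and \eqref{eq:phi} show that
\begin{align*}
\mathcal R&\geq2\int_0^{t_0}\Big((\dot\vp-\xi/r)Iq+I\xi\vp-rI\vp\dot\vp+S\vp\Big)dt\\
&=2\int_0^{t_0}\Big(NI(q-r\vp)_+^2-\frac Sr(q-r\vp)+\frac{Sq}r\Big)dt
\geq\int_0^{t_0}\Big(\frac{2Sq}r-\frac{S^2}{2Nr^2I}\Big)dt.
\end{align*}
Here $S\leq\lam[s_0]\,s\leq\lam[s_0]\,rI$. So the last term contributes at most $C/N$, with $C$ independent of $N$. From \eqref{eq:sum} and \eqref{eq:a} we conclude that
\begin{equation}\label{eq:oneD}
\int|\Delta u|^2dV\geq\frac{\mathcal D(u)^2}{|\Om|}+\int_0^{s_0}\Big(\frac1a+\frac{2S}{rI}\Big)I^2(\pa_sv)^2ds-\frac CN.
\end{equation}
When $\sigma_1=\sigma_2$ we have $1/a=\lam$ and $S=0$. In general, the excess $2S/(rI)$ compensates for the difference between $1/a$ and $\lam$.

\begin{lemma}\label{Hardy}
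Let $a>0$ and $S$ be bounded measurable functions on $(0,s_0)$ satisfying \eqref{eq:Jensen}, and put $W=1/a+2S/(rI)$. If $v$ is non-increasing and locally Lipschitz on $(0,s_0]$ and $v(s_0)=0$, then
\[
\int_0^{s_0}WI^2(\pa_sv)^2ds\geq k^4\int_0^{s_0}v^2ds.
\]
\end{lemma}
\begin{proof}
Let $\rho=j^2\overline U$. We first show that
\begin{equation}\label{eq:cumulative}
\int_0^s\frac\rho W\leq\int_0^s\frac\rho\lam\qquad\text{for }0<s\leq s_0.
\end{equation}
Introduce
\[
K=\frac{2j}r,\qquad x=\frac{\lam_0\Sigma}s,\qquad b=\frac1{1+Kx},\qquad\kappa=1-\frac U{\overline U},\qquad e=1-\frac{\lam_0}\lam.
\]
Lemma \ref{elementary} gives $2j'\leq K\leq2/n\leq1/2$, and Lemma \ref{ball} gives $0\leq e\leq\kappa$. By \eqref{eq:Jensen}, $0\leq x<1$ and $S\geq\lam_0sx/(1-x)$. Hence $W\geq1/a+\lam_0Kx/(1-x)$. For $A,B>0$ one has $(A+B)^{-1}\leq b^2/A+(1-b)^2/B$, and therefore
\begin{equation}\label{eq:W}
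\frac1W\leq b^2\Big(a+\frac{Kx(1-x)}{\lam_0}\Big).
\end{equation}
This also holds when $x=0$. Next, $Kx=2\lam_0\Sigma/(rI)$, and \eqref{eq:means} gives
\[
s\,\pa_s\log\rho=2j'-\kappa,\qquad s\,\pa_s\log(rI)=1+\frac K2-j'.
\]
It follows that, almost everywhere,
\[
\frac{\lam_0}{\rho b^2}\,\pa_s(\rho b\Sigma)=(2j'-\kappa)x(1+Kx)+1-e-\lam_0a+Kx^2\Big(1+\frac K2-j'\Big).
\]
On the other hand, by \eqref{eq:W},
\[
\frac{\lam_0}{\rho b^2}\Big(\frac\rho\lam-\frac\rho W\Big)\geq(1-e)(1+Kx)^2-\lam_0a-Kx(1-x).
\]
The second right-hand side exceeds the first by
\[
x\Big((K-2j')\Big(1+\frac{Kx}2\Big)+\kappa(1+Kx)-eK(2+Kx)\Big),
\]
which is nonnegative because $2j'\leq K\leq1/2$ and $0\leq e\leq\kappa$. Thus $\rho/\lam-\rho/W\geq\pa_s(\rho b\Sigma)$. The function $\rho b\Sigma$ is nonnegative and tends to $0$ as $s\to0$, so \eqref{eq:cumulative} follows by integration.

We finish with Schur's test. Let $g=\rho/(sW)$. By \eqref{eq:defs}, $\rho/(s\lam)=-k^{-4}\pa_sU$. For fixed $s$ the function $\tau\mapsto\min\{s/\tau,1\}$ is positive and non-increasing, so \eqref{eq:cumulative} implies
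\[
\int_0^{s_0}\min\{s,\tau\}\,g(\tau)\,d\tau\leq-k^{-4}\int_0^{|\Om|}\min\{s,\tau\}\,\pa_\tau U\,d\tau=k^{-4}s\overline U=k^{-4}WI^2g(s).
\]
With $f=-\pa_sv$, we conclude that
\[
\int_0^{s_0}v^2ds=\iint\min\{s,\tau\}f(s)f(\tau)\,ds\,d\tau\leq\iint\min\{s,\tau\}f(s)^2\frac{g(\tau)}{g(s)}\,ds\,d\tau\leq k^{-4}\int_0^{s_0}WI^2f^2ds,
\]
where the double integrals are over $(0,s_0)^2$.
\end{proof}

The functions $a$ and $S$ depend on $N$, but Lemma \ref{Hardy} applies for each $N$. We insert it in \eqref{eq:oneD}, use $\int v^2ds=\int u^2dV$, and let $N\to\infty$. This gives \eqref{eq:goal} and proves Theorem \ref{Key}.

\subsection{Proof of Theorem \ref{Main}}
The right-hand side of \eqref{eq:key} is nonnegative. Taking the infimum in \eqref{eq:tone}, we obtain $\Gamma(\Om)\geq\Gamma(\Om^\sharp)$.

The proof also identifies the minimum. Applying \eqref{eq:goal} with $\Om=B_R$ and recalling \eqref{eq:upper}, we find that $\Gamma(B_R)=k^4$. In particular, $k$ is the only root in $(k_0,k_1)$ of the equation $(XZ'-X'Z)(R)=0$, and $U$ is a first eigenfunction of the clamped ball.

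\subsection{Proof of Theorem \ref{Equality}}
Since $\Om$ is bounded, the embedding $W_0^{2,2}(\Om)\subset L^2(\Om)$ is compact, and $\Gamma(\Om)$ is attained by some $u\neq0$. If $\Gamma(\Om)=\Gamma(\Om^\sharp)$, then Theorem \ref{Key} gives $\mathcal D(u)=0$. By \eqref{eq:deficit} and the equality case of the isoperimetric inequality, for almost every $t>0$ the set $\{|u|>t\}$ is a ball or is empty, up to a null set. These sets are nested and have bounded volume. Hence $\{u\neq0\}$ agrees almost everywhere with a ball $B$, and $|B\setminus\Om|=0$.

Suppose that $|B|<|\Om|$, and let $\widetilde B$ be the concentric ball of volume $|\Om|$. Extended by zero, $u$ belongs to $W_0^{2,2}(\widetilde B)$ and attains $\Gamma(\widetilde B)$. It therefore solves $\Delta^2u=\Gamma(\widetilde B)u$ in $\widetilde B$, and is real analytic there. As $u$ vanishes on an open annulus, it vanishes identically, a contradiction. So $|B|=|\Om|$, and $\Om$ coincides with $B$ up to a null set.

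\end{document}
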